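\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}\newcommand{\Hh}{\mathcal H}\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}\newcommand{\W}{\mathcal W}\newcommand{\X}{\mathcal X}
\newcommand{\Nn}{\mathcal N}\newcommand{\B}{\mathfrak B}\newcommand{\ul}{\mathrm{ul}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title{On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation with a generic nonlinearity}
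\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the NLS in $\R^3$ with a smooth, energy subcritical nonlinearity. We prove that, if the nonlinearity avoids a fixed meagre and Haar null set, then \emph{every} ground state satisfying Weinstein's conditions for orbital stability is asymptotically stable in $H^1$, with scattering. Neither a Fermi golden rule nor any hypothesis on internal modes, embedded eigenvalues or threshold resonances is imposed. The proof rests on a single criterion, the absence of formal breathers, which is shown to fail only in codimension at least two.
\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{NLS}
\im u_t=-\Delta u+f(u),\qquad f(u)=\beta(|u|^2)u,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
near a ground state which satisfies the classical conditions for orbital stability \cite{W2,GSS}.

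Cuccagna \cite{Cu2} proved that a Schwartz solution starting near such a ground state splits asymptotically into a moving soliton and a free wave. He assumed that the linearization has no embedded eigenvalues, that its thresholds are regular, that its eigenvalues satisfy non resonance conditions, and that a nonlinear Fermi golden rule (FGR) holds. Bambusi \cite{Ba} treated data in $H^1$, and Cuccagna and Maeda \cite{CM2} gave a simpler proof by refined profiles. Both papers need hypotheses of the same four kinds. The subject goes back to \cite{SW1,BP,Si,SW2}; see also \cite{GS,Cu1} and the survey \cite{CM1}.

These hypotheses have long been expected to hold generically \cite{GS,Cu2,CM1}. As noted in \cite[Remark 1.6]{CM1}, this was proved for the FGR only in very special models, such as the point nonlinearity of \cite{KKS}. For small solutions of a Klein--Gordon equation see \cite{BC}. Embedded eigenvalues were excluded for pure powers by Kim \cite{Kim}, and their behaviour under perturbation of the potential is studied in \cite{CPV}.

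Here we remove all four hypotheses for a generic $\beta$, and for all its stable ground states at once. This is more than the genericity of the hypotheses. Along a branch of ground states they can fail at isolated frequencies in a way that survives perturbations of $\beta$, for instance when a harmonic of an eigenvalue crosses the threshold. We therefore need a stability criterion which fails only in codimension two.

There are three difficulties. First, at a singular threshold the usual Strichartz estimates for the linearization are not available. We use only estimates for $e^{\im t\Delta}$, and we control the part of the solution near the threshold in $L^4_t$ rather than $L^2_t$. Second, the first harmonic in the continuous spectrum need not radiate, so a fixed normal form does not suffice. We use a compactness argument instead. Third, a change of $\beta$ also moves the ground state and all the modes. We choose perturbations that act only far out in the tail of the soliton, where their effect can be computed.

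\subsection{Statement of the main result}

Fix $p\in(1,5)$. Let $\B$ be the Fr\'echet space of real $\beta\in C^\infty([0,\infty))$ with $\beta(0)=0$ and $\sup_s(1+s)^{k-(p-1)/2}|\beta^{(k)}(s)|<\infty$ for all $k$. We call $\phi$ a \emph{stable ground state} if the following hold.
\begin{itemize}
\item[(H1)] $\beta\in\B$.
\item[(H2)] $\phi\in H^1$ is positive and radial, and $\Delta\phi-\omega\phi=f(\phi)$ with $\omega>0$.
\item[(H3)] $L_+=-\Delta+\omega+\beta(\phi^2)+2\beta'(\phi^2)\phi^2$ has exactly one negative eigenvalue and no radial kernel.
\item[(H4)] $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2>0$ on the branch through $\phi$ given by (H3).
\end{itemize}
These correspond to (H1)--(H5) of \cite{Cu2}. For $P=(\theta,y,\omega',v)$ put $\Phi_P=e^{\im\theta+\frac\im2v\cdot(x-y)}\phi_{\omega'}(x-y)$.

\begin{theorem}\label{main}
There is a meagre and Haar null set $\B_0\subset\B$ with the following property. Let $\beta\notin\B_0$, let $\phi$ be any stable ground state for $\beta$, and let $v_1\in\R^3$. There are $\varepsilon_0,C>0$ such that, if
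$$\varepsilon:=\inf_{\theta,y}\|u_0-\Phi_{(\theta,y,\omega,v_1)}\|_{H^1}<\varepsilon_0,$$
then there are $C^1$ functions $\theta(t),y(t)$ and $\omega_\pm,v_\pm,h_\pm$, with $\|h_\pm\|_{H^1}+|\omega_\pm-\omega|+|v_\pm-v_1|\le C\varepsilon$, such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-\Phi_{(\theta(t),y(t),\omega_\pm,v_\pm)}-e^{\im t\Delta}h_\pm\|_{H^1}=0 .
\end{equation}
\end{theorem}

Haar null means shy in the sense of \cite{HSY}. To state the criterion, let
$$\mathbf f(X)=\beta(X^1X^2)X,\qquad V=\mathbf f'(\phi,\phi),\qquad \Hh_\mu=-\Delta+\omega-\mu\sigma_3+V,$$
where $X=(X^1,X^2)$ and $\sigma_3=\operatorname{diag}(1,-1)$. For $\mu>0$, call a continuous $X:\R^3\to\C^2$ \emph{localized} (at frequency $\mu$) if it tends to $0$ at infinity, $X^2\in L^2$, and $X^1\in L^2$ unless $\mu=\omega$. Let $\Sigma$ be the set of $\mu>0$ for which $\Hh_\mu X=0$ has a nonzero localized solution. It consists of the positive eigenvalues of the linearization, embedded or not, together with $\omega$ if this is a resonance. Let $\Z\Sigma$ be the additive group that it generates.

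\begin{definition}
A \emph{formal breather of order $N$} is a nonzero family $(X_\mu)_{0<\mu\le N}$ of localized functions, all but finitely many equal to $0$, such that
\begin{equation}\label{formal}
\Hh_\mu X_\mu+S_\mu=0\qquad\text{for all }0<\mu\le N .
\end{equation}
Here $S_\mu$ is the coefficient of $e^{-\im\mu t}$ in the formal Taylor expansion of $\mathbf f\big((\phi,\phi)+\sum_{\nu<\mu}X_\nu e^{-\im\nu t}\big)$.
\end{definition}

\begin{itemize}
\item[(H5)] There is $N\ge\max(\Sigma\cup\{2\omega\})$, with $N=2\omega$ if $\omega\in\Z\Sigma$, for which there is no formal breather of order $N$.
\end{itemize}

Theorem \ref{main} is the combination of the next two results.

\begin{theorem}\label{crit}
Under (H1)--(H5) the conclusion of Theorem \ref{main} holds for $\phi$.
\end{theorem}

\begin{theorem}\label{gen}
The set of $\beta\in\B$ having a stable ground state which violates (H5) is contained in a countable union of closed, nowhere dense, Haar null sets.
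\end{theorem}

\begin{remark}
Suppose that there is one simple mode $\lambda$, and $(j-1)\lambda<\omega<j\lambda$. The classical FGR says that \eqref{formal} has no localized solution at $\mu=j\lambda$ when $X_\lambda\ne0$. For (H5) it is enough that this happens at some harmonic. Resonances among the modes, embedded eigenvalues and singular thresholds are all compatible with (H5).
\end{remark}

\begin{remark}
We do not prove that $\B_0$ can be taken empty, and we have no counterexample. For a given explicit $\beta$, (H5) remains to be checked. The restriction $N=2\omega$ in (H5) serves to exclude a slowly spreading cloud of mass around the soliton.
\end{remark}

In Sect.\ \ref{s3} we compare the forward and backward Duhamel formulas. This splits $u$ into a localized part, a part near the threshold, and a part in $L^2_tW^{1,6}$. In Sect.\ \ref{s4} we show that the last part controls the square of the second one and a power of the local distance to the solitons: otherwise a rescaling produces a formal breather. Sect.\ \ref{s5} deduces scattering. Sects.\ \ref{s6}--\ref{s7} prove Theorem \ref{gen} and are independent of Sects.\ \ref{s3}--\ref{s5}.

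Several tools are borrowed. The splitting into incoming and outgoing waves is due to Enss \cite{En}. The pairing of two Duhamel formulas is from \cite{CKSTT}, and Tao \cite{Tao} used both to construct attractors. Reduction to a rigidity statement is in the spirit of \cite{MM}, and the study of the time spectrum of a limit is in the spirit of \cite{KK}. The choice of base points resembles \cite{PQS}. The system \eqref{formal} is the positive frequency part of the recursion for the refined profile of \cite{CM2}.

As for notation, $\jp x=(1+|x|^2)^{1/2}$ for $x\in\R^3$, and $\jp t=1+|t|$ for real $t$. We set $\W_\sigma=\jp x^{-\sigma}H^1$ and $\X_\sigma=\jp x^{-\sigma}W^{1,4}$. Thus $\X_{\sigma+1}\subset\W_\sigma$, $\X_\sigma\X_{\sigma'}\subset\X_{\sigma+\sigma'}$ and $\W_{\sigma+1}\subset\jp x^{-\sigma}W^{1,4/3}$. The norm $\|\cdot\|_\ul$ is the supremum of the $H^1$ norms over unit balls. We write $D=\im\partial_t$, so that $e^{-\im\tau t}$ has frequency $\tau$. The spectrum of a function of $t$ is the support of its Fourier transform in $\tau$.

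\section{Linearization and set up}\label{s2}

By Galilean invariance and time reversal we take $v_1=0$ and $t\to+\infty$. The following facts are standard; see \cite{W1,W2,GSS,Caz}.

\begin{lemma}\label{mod}
Assume (H1)--(H4), and let $\varepsilon$ be small.
\begin{itemize}
\item[(1)] $u$ is global and lies in $L^2_{\rm loc}W^{1,6}$. We have $u(t)=\Phi_{P(t)}+\eta(t)$, where $P=(\theta,y,\omega(\cdot),v)$ is $C^1$, $\Re\int\im\eta\,\overline{\partial_P\Phi_P}=0$, and $\|\eta\|_{H^1}+|\omega(t)-\omega|+|v|\lesssim\varepsilon$.
\item[(2)] $|\dot\omega|+|\dot v|+|\dot y-v|+|\dot\theta-\omega(t)-|v|^2/4|\lesssim\|\eta\|_\ul$. For $P'$ near $P(t)$ we have $\|\eta(t)\|_\ul+|P(t)-P'|\lesssim\|u(t)-\Phi_{P'}\|_\ul$.
\item[(3)] Let $\mathcal I$ denote energy, mass and momentum. For $(\omega',v)$ near $(\omega,0)$ and $w$ near the orbit of $\phi$,
$$\inf_{\theta,y}\|w-\Phi_{(\theta,y,\omega',v)}\|_{H^1}^2\lesssim|\mathcal I(w)-\mathcal I(\Phi_{(0,0,\omega',v)})|.$$
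\item[(4)] An $H^1$ solution of the linearized equation which is a polynomial in $t$ takes values in the span of the $\partial_P\Phi_P$ at $P=(0,0,\omega,0)$.
\end{itemize}
\end{lemma}

Claim (2) has local norms because the orthogonality conditions involve only exponentially decaying functions.

We identify a complex function $J$ with the pair $(J,\bar J)$, and extend real linear and real polynomial maps to pairs. Then $f$ becomes $\mathbf f$ and $f'(\phi)$ becomes $V$. Put
$$R(\tau)=\big((\tau+\im0)\sigma_3+\Delta-\omega\big)^{-1},\qquad \Sigma_0=\{0,\pm\omega\}\cup\pm\Sigma .$$

\begin{lemma}\label{spec}
$\Sigma$ is finite. The localized solutions of $\Hh_\mu X=0$ form a finite dimensional space, and are the bounded solutions of $X=R(\mu)VX$. For large $\sigma$, $1-VR(\tau)$ is invertible on $\W_\sigma$ when $\tau\notin\Sigma_0$. Outside a neighbourhood of $\Sigma_0$ the inverse has bounded $\tau$--derivatives up to order $\sigma-2$, uniformly under small changes of $\omega$.
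\end{lemma}
\proof $V$ decays exponentially. Hence $VR(\tau)$ is compact, tends to $0$ as $|\tau|\to\infty$, and has bounded derivatives of the stated orders away from $\pm\omega$ \cite{Ag,JK}. Let $\tau>0$, $J=VR(\tau)J$ and $X=R(\tau)J$. If $\tau\le\omega$, then $X$ is localized. If $\tau>\omega$, then $\int\bar X\cdot J=\int\bar X\cdot VX$ is real. So $\widehat{J^1}$ vanishes on $|\xi|^2=\tau-\omega$, and $X\in L^2$ \cite{Ag}. Conversely, a localized solution satisfies $X=R(\tau)VX$. Negative $\tau$ are symmetric. On exponentially weighted spaces $VR$ is analytic in $\sqrt{\tau-\omega}$ near $\tau\ge0$, including $\tau=\omega$. The analytic Fredholm theorem shows that $\Sigma$ is finite. \qed

\section{Decomposition of the solution}\label{s3}

Assume (H1)--(H5). We fix constants in the following order.
\begin{itemize}
\item An integer $M\ge2$ with $M\min(\Sigma\cup\{\omega\})\ge N$. We put $n=10M+1$ and $n_1=n^{n+1}$.
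\item $\delta>0$ such that distinct sums of at most $n_1$ elements of $\Sigma_0$ are more than $10n_1\delta$ apart. We put $\delta_0=\sqrt\delta/10$.
\item $\sigma$, large in terms of $M$, and $s=2\sigma+4$.
\item A large $K$, and finally a small $\varepsilon_0$.
\end{itemize}

\subsection{Incoming and outgoing waves}

Let $\mathcal L=\im\partial_t+\Delta$. Its forward and backward inverses are
$$\K^+F=-\im\int_{-\infty}^te^{\im(t-t')\Delta}F(t')dt',\qquad \K^-F=\im\int_t^\infty e^{\im(t-t')\Delta}F(t')dt'.$$
Let $\mathbf e_1,\dots,\mathbf e_6$ be the coordinate vectors and their opposites. Write $1=\sum_{j=0}^6m_j(\xi)$, where $m_0$ is smooth and supported in $|\xi|\le2\delta_0$. For $j\ge1$, $m_j$ is a symbol of order $0$ supported in $\{|\xi|\ge\delta_0,\ \xi\cdot\mathbf e_j\ge|\xi|/2\}$. We regard the $m_j$ as Fourier multipliers. Take an even $\varrho\in C_c^\infty(-\delta/2,\delta/2)$ equal to $1$ on $[-\delta/4,\delta/4]$, and set
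$$\Pi=\varrho(\mathcal L)m_0,\qquad \Pi'=(1-\varrho(\mathcal L))\mathcal L^{-1}m_0 .$$
Both have the form $\int k(h)e^{\im h\Delta}m_0F(t-h)dh$ with $k$ bounded and rapidly decreasing. Also $m_0\K^\pm=\Pi'+\K^\pm\Pi$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. With $\vartheta_j=\vartheta((x-y)\cdot\mathbf e_j)$, put
$$\T_y=\Pi'+\sum_{j\ge1}\big(\vartheta_j\K^-m_j+(1-\vartheta_j)\K^+m_j\big),\qquad \T^+=\Pi'+\sum_{j\ge1}\K^+m_j .$$

\begin{lemma}\label{T}
Let $|y(t-h)-y|\le1+\delta_0|h|/100$ for all $h$. Let $\sigma_1,\sigma_2\ge0$ and $\sigma_1+\sigma_2\le\sigma_0-2$. Then
\begin{multline*}
\|\T_yF(t,\cdot+y)\|_{\X_{\sigma_1}}+\|V[\T^+F(t,\cdot+y)]\|_{\W_{\sigma_0}}\\
\lesssim\int|h|^{-3/4}\jp h^{-\sigma_2}\|F(t-h,\cdot+y(t-h))\|_{\W_{\sigma_0}}dh .
\end{multline*}
If $\sigma_1+\sigma_2\le\sigma_0-3$, the contribution of each $h\ne0$ is a compact operator.
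\end{lemma}
\proof Take $y=0$. The term $\Pi'$ is harmless, since $e^{\im h\Delta}m_0$ costs only a power of $\jp h$. Consider $(1-\vartheta_j)m_je^{\im h\Delta}$ with $h>0$, on the region $1+|x|+h\approx2^l$. The other sign is symmetric. For $x\cdot\mathbf e_j\le1$ and $\xi\in\operatorname{supp}m_j$ we have $|x-2h\xi|\ge h|\xi|-1$ and $|x-2h\xi|\ge|x|-2h|\xi|$. Hence $4|x-2h\xi|\ge|x|+h|\xi|-3$.

Split the source smoothly at distance $c2^l$ from $y(t-h)$, with $c$ small. For the inner part and large $l$, the phase $(x-x')\cdot\xi-h|\xi|^2$ has gradient $\gtrsim2^l+h|\xi|$. Each integration by parts gains $2^{-l}|\xi|^{-1}$, so the kernel and its derivatives decay faster than any power of $2^l$. The outer part has $W^{1,4/3}$ norm $\lesssim2^{-l(\sigma_0-1)}$. To it we apply Mikhlin's theorem and $\|e^{\im h\Delta}\|_{L^{4/3}\to L^4}\lesssim h^{-3/4}$, as we do to the whole source for bounded $l$. Summing over $2^l\gtrsim\jp h$ gives the first bound.

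For $V\T^+$ the same argument applies on $|x|\le c\jp h$, and elsewhere $V$ supplies the decay. Compactness follows from the spare weight and from $e^{\im h\Delta}\W_{\sigma_0}\subset H^3_{\rm loc}$. \qed

\subsection{The three components}

Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\mathsf F(x,u)=\zeta(K^{-1}\jp x^s|u|)f(u)$. Since $f$ vanishes to third order at $0$,
\begin{equation}\label{Fb}
|\partial_x^\alpha\partial_u^j\mathsf F|\lesssim_K\jp x^{(j-3)s}.
\end{equation}
Consequently, if $|\Phi|+|\nabla\Phi|\le K\jp x^{-s}$, then
\begin{equation}\label{Lip}
\|\mathsf F(\cdot,u)-f(\Phi)\|_{\W_{2s-2}}\lesssim_K\|u-\Phi\|_\ul .
\end{equation}

Fix $T\ge1$; no constant will depend on it. Extend $y(t)$ by constants outside $[0,T]$, and set
$$F=1_{[0,T]}\mathsf F(x-y(t),u),\qquad E=1_{[0,T]}f(u)-F .$$
Define $g_\pm$ by $1_{[0,T]}u=\K^\pm F+g_\pm$. Each $g_\pm$ is $\K^\pm E$ plus free waves issuing from $u(0)$ and $u(T)$, cut off in time. Put
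\begin{multline*}
G(t)=\sum_\pm\|g_\pm\|_{L^2([t-1,t+1],W^{1,6})}+\|E\|_{L^2([t-1,t+1],W^{1,6/5})}\\+1_{\operatorname{dist}(t,\{0,T\})\le1},
\end{multline*}
and $\|G\|^2=\sum_{j\in\Z}\sup_{[j,j+1]}G^2$. The endpoint Strichartz estimate \cite{KT} gives
\begin{equation}\label{G}
\|G\|\lesssim1+\|E\|_{L^2W^{1,6/5}}<\infty .
\end{equation}
Inserting $1=\sum m_j$ and using both formulas for $u$, we obtain on $[0,T]$
\begin{equation}\label{dec}
\begin{gathered}
u=A+B+g,\qquad A(t)=\T_{y(t)}F(t),\qquad B=\K^+\Pi F,\\
g=m_0g_++\sum_{j\ge1}\big(\vartheta_jm_jg_-+(1-\vartheta_j)m_jg_+\big).
\end{gathered}
\end{equation}
By \eqref{Lip} and Lemma \ref{T}, $A(t,\cdot+y(t))$ is bounded in $\X_s$. The bound is independent of $K$ if $\varepsilon_0$ is small in terms of $K$. We choose $K$ so that
\begin{equation}\label{K}
|A|+|\Phi_P|+|\nabla\Phi_P|\le\tfrac K4\jp{x-y(t)}^{-s}.
\end{equation}
Finally we set
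$$b(t)=\|\Pi F(t)\|_{L^1},\qquad d(t)=\big\|1_{[0,T]}\|\eta\|_\ul\big\|_{L^2(t-1,t+1)},\qquad Y=b+d^M .$$
The function $Y$ is uniformly bounded, and it decays rapidly away from $[0,T]$.

\begin{lemma}\label{BE}
We have $\|B(t)\|_{W^{1,\infty}}\lesssim\int\jp h^{-3/2}b(t-h)dh$ and $\|B\|_{L^4L^6}\lesssim\|b\|_{L^4}$. Moreover
\begin{equation}\label{E}
\|E\|_{L^2W^{1,6/5}}\lesssim\varepsilon\big(\|b\|_{L^4}^2+\|G\|\big).
\end{equation}
\end{lemma}
\proof $\Pi F$ has bounded frequency support in $x$, so its $L^1$ norm controls its $W^{1,q}$ norms. The first bound is then the dispersive estimate.

For the second we use Whitney squares, as in \cite{Fo}. The region $t-t'\lesssim1$ is trivial. Let $I\times I'$ be a square of side $2^l$ at distance $\approx2^l$ from the diagonal. By Strichartz estimates its contribution in $L^4(I,L^3)$ is $\lesssim\|b\|_{L^2(I')}\lesssim2^{l/4}\|b\|_{L^4(I')}$. By dispersion its contribution in $L^4(I,L^\infty)$ is $\lesssim2^{-l/2}\|b\|_{L^4(I')}$. In $L^4(I,L^6)$ we get $2^{-l/8}$, which is summable.

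On the support of $E$ we have $|u|\ge K\jp{x-y}^{-s}$. By \eqref{K}, there $|u|\lesssim|\eta|$, $|u|\lesssim|B|+|g|$ and $|\nabla u|\lesssim|\eta|+|\nabla\eta|$. Also $|E|+|\nabla E|\lesssim(|u|^2+|u|^4)(|u|+|\nabla u|)$. Where $|g|\le|B|$, this is $\lesssim|B|^2(|\eta|+|\nabla\eta|)$, because $B$ is bounded. Its $L^{6/5}$ norm is $\lesssim\varepsilon\|B\|_{L^6}^2$. Where $|g|>|B|$, it is bounded by
$$|g||\eta|(|\eta|+|\nabla\eta|)+|\eta|^4(|g|+|\nabla g|)+|\eta|^3|g|(|\nabla A|+|\nabla B|).$$
Use $g\in W^{1,6}\subset L^\infty$, $\nabla A\in L^4$, $\nabla B\in L^\infty$, and the bounds for $\eta$ in $H^1$, $L^6$, $L^{36/7}$ and $L^{18/5}$. The $L^{6/5}$ norm is $\lesssim\varepsilon\|g\|_{W^{1,6}}$. \qed

\section{A substitute for the Fermi golden rule}\label{s4}

\begin{proposition}\label{key}
There are $C,\varepsilon_0>0$ such that, for $\varepsilon<\varepsilon_0$, the following holds. If $Y(t)\le2Y(t_0)\jp{t-t_0}^{1/3}$ for all $t$, then
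$$Y(t_0)^2\le C\sup_t\jp{t-t_0}^{-2/3}G(t).$$
\end{proposition}

\proof Suppose not. There is then a sequence of solutions and of times $T,t_0$, whose index we omit, with $\varepsilon\to0$, $Y_0:=Y(t_0)>0$ and
\begin{equation}\label{contra}
G(t)\le o(1)Y_0^2\jp{t-t_0}^{2/3}\quad\text{for all }t .
\end{equation}
The last term of $G$ forces $\operatorname{dist}(t_0,\{0,T\})\gg Y_0^{-3}\gtrsim1$. Hence $t_0\in[0,T]$, since $Y$ decays rapidly outside this interval. Now $\Pi$ annihilates the source $f(\Phi_{P(t)})$ of an exact soliton, and $d\lesssim\varepsilon$. So $Y_0\to0$. Put
$$d_0=Y_0^{1/M},\qquad L=d_0^{-1/6},\qquad \rho=d_0^{1/5}.$$

\emph{Step 1: an inertial frame.} Using the symmetries, arrange that $t_0=0$ and $P(0)=(0,0,\omega_0,0)$. Then multiply all functions by $e^{-\im\omega_0t}$. We keep the names of the functions and of the conjugated operators. The boost is $O(\varepsilon)$, so Lemmas \ref{T} and \ref{BE} still apply, and the operators converge along the sequence. The symbol of $\Pi$ is now supported in $|\tau-\omega|<\delta$. Until we pass to the limit, $\phi,V,R$ refer to $\omega_0$. We write $\T=\T_0$, which commutes with time translations.

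Since $d(t)\lesssim d_0\jp t$, Lemma \ref{mod}(2) gives
$$|y(t)|+\big\|\|u-\phi\|_\ul\big\|_{L^2(t-1,t+1)}\lesssim d_0\jp t^3\lesssim d_0^{1/2}\qquad(|t|\le2L).$$
Set $J=1_{|t|\le L}(F-f(\phi))$ and $a=\T J$. For a function of time let $|\cdot|_t$ be its norm in $L^2([t-1,t+1],\W_\sigma)$. By \eqref{Lip},
\begin{equation}\label{J}
|J|_t\lesssim\min(d_0\jp t^3,d_0^{1/2}).
\end{equation}
The same holds with $\W_{2s-2}$ in place of $\W_\sigma$, and $J$ is bounded in $L^\infty\W_{2s-2}$. So $J$ is $O(\rho)$ in $L^5([t-1,t+1],\W_{2s-2})$. Lemmas \ref{T} and \ref{BE} give
\begin{equation}\label{aB}
\|a(t)\|_{\X_s}\lesssim\rho,\qquad\|B(t)\|_{W^{1,\infty}}\lesssim\min(1,Y_0\jp t^{1/3}).
\end{equation}
We have $\T f(\phi)=\T^+f(\phi)=\phi$. The derivation of \eqref{dec}, with the half spaces centred at $0$, gives for $|t|\le L/2$
\begin{equation}\label{loc}
u=\phi+a+B+g',\qquad V(u-\phi)=V\T^+J+VB+g''.
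\end{equation}
By Lemma \ref{T} the sources at times $|t'|>L$ contribute $O(L^{6-s})=o(Y_0^2)$. So the local $L^2_t$ norms of $g'$ in $W^{1,4}+W^{1,6}$, and of $g''$ in $\W_\sigma$, are $o(1)Y_0^2\jp t^{2/3}$.

\emph{Step 2: the equation for $J$.} Consider the Taylor expansion of $f(\phi+a+B)$ in $(a,B)$. Let $\Nn(a,B)$ consist of $\frac12f''(\phi)B^2$ and of the terms of degree $2,\dots,n$ that are at most linear in $B$. Each monomial has an exponentially decaying coefficient or two factors $a$. So it maps $\X_{2\sigma/3}\times W^{1,\infty}$ to $\W_{\sigma+1}$. Also $\T$ maps $\W_\sigma$ to $\X_{2\sigma/3}$, with $\sigma_2=\sigma/4$ in Lemma \ref{T}. We claim that, on all of $\R$,
\begin{equation}\label{eqJ}
\begin{gathered}
J=V\T^+J+VB+\Nn(\T J,B)+e,\\
|e|_t\le o(1)Y_0^2W(t),\qquad W(t):=\jp t^{2/3}\jp{t/\sqrt L}^{48M}.
\end{gathered}
\end{equation}
For $|t|\ge L/3$ this is trivial, since $|e|_t\lesssim1$ and $Y_0^{-2}=L^{12M}$. For $|t|\le L/2$, insert \eqref{loc} in $\mathsf F$. By \eqref{Fb}, dropping $g'$ costs $O(\|g'\|_{W^{1,4}+W^{1,6}})$ in $\W_\sigma$.

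Next expand to second order in $B$ at the point $\phi+a$, near which $\mathsf F=f$. By \eqref{Fb} the remainder and its explicit $x$--derivative are
$$\lesssim\min(\jp x^{-s}|B|^2,|B|^3)\le\jp x^{-s/2}|B|^{5/2}.$$
In the same way its derivative in $B$ is $\lesssim\jp x^{-s/2}|B|^{3/2}$, and its derivative in $\phi+a$ is $\lesssim\jp x^{s/2}|B|^{5/2}$. As $\phi+a\in\X_s$, the remainder is $O(\|B\|_{W^{1,\infty}}^{5/2})$ in $\W_\sigma$.

Replacing $f''(\phi+a)$ by $f''(\phi)$ costs $O(\rho\|B\|^2_{W^{1,\infty}})$. Truncating the expansions in $a$ costs $O(\rho^n)=o(Y_0^2)$. Finally $Va-V\T^+J=g''-Vg'$ by \eqref{loc}. This proves \eqref{eqJ}.

From now on we work with pairs. Let $q\in C_c^\infty(-2\delta,2\delta)$ be even and equal to $1$ on $[-\delta,\delta]$. Put
$$Z_\nu=q(D-\nu)J,\quad Z=\sum_{\nu\in\Sigma_0}Z_\nu,\quad \mathcal S=\Big(1-\sum_{\nu\in\Sigma_0}q(D-\nu)\Big)(1-VR(D))^{-1}.$$
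The spectrum of $B$ lies within $\delta$ of $\pm\omega$, and outside these intervals the symbol of $\T^+$ is $R(\tau)$. Therefore
\begin{equation}\label{fix}
J=Z+\mathcal S\big(\Nn(\T J,B)+e\big).
\end{equation}
Given a centre $t_1$, we write $O^*(c)$ for a function with $|\cdot|_t\lesssim c\jp{t-t_1}^{C}$, where $C$ depends only on $M$. We define $o^*(c)$ in the same way. For functions with bounded spectrum such bounds also hold pointwise in $t$. By Lemma \ref{spec}, commuting $\mathcal S$ with $t$ shows that its norm between unit intervals at distance $l$ is $\lesssim\jp l^{2-\sigma}$. Since $\sigma$ is large, $\mathcal S$ preserves these classes. So does $\T$, with values in $\X_{2\sigma/3}$.

\emph{Step 3: the size of the modes.} Define weights by $w_{\pm\lambda}=\lambda$ for $\lambda\in\Sigma\setminus\{\omega\}$, $w_{\pm\omega}=N/2$ and $w_0=0$. For $\nu\ne0$ we have $\max(|\nu|,N/M)\le w_\nu\le N$. Put
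$$\alpha(t)=\max_{\nu\in\Sigma_0\setminus\{0\}}\|Z_\nu(t)\|_{\W_\sigma}^{1/w_\nu},\qquad \mathfrak s=\sup_t\alpha(t)^N/W(t).$$
We claim that $\mathfrak s\gtrsim Y_0^2$. Otherwise, along a subsequence and with centre $0$, we have $Z_{\pm\omega}=o^*(Y_0)$ and $Z_\nu=o^*(d_0)$ for all $\nu\ne0$. Now $\Pi F(0)$ equals the first component of $\Pi Z_\omega(0)$ up to $O(L^{-\infty})$. So $b(0)=o(Y_0)$.

By \eqref{J}, \eqref{aB} and \eqref{fix}, $J=Z_0+o^*(d_0)$ with $Z_0=O^*(d_0)$. By the compactness in Lemma \ref{T}, a subsequence of $a/d_0$ converges in $L^2_{\rm loc}\X_{2\sigma/3}$ to some $a^\infty$ of polynomial growth. By \eqref{loc}, $(u-\phi)/d_0$ has the same limit in the norm $\|\cdot\|_\ul$, locally in $L^2_t$. By \eqref{contra} and \eqref{eqJ}, $a^\infty$ solves the linearized equation, and $J^\infty=Va^\infty$ satisfies $J^\infty=VR(D)J^\infty$. The spectrum lies in $[-2\delta,2\delta]$, hence in $\{0\}$ by Lemma \ref{spec}. Thus $a^\infty$ is a polynomial in $t$. By Lemma \ref{mod}(4) it is tangent to the manifold of solitons, and Lemma \ref{mod}(2) gives $d(0)=o(d_0)$. This contradicts $Y_0=b(0)+d(0)^M$, and the claim is proved.

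Choose $t_1$ with $\alpha(t_1)^N\ge\mathfrak sW(t_1)/2$, and write $\alpha=\alpha(t_1)$. By \eqref{J}, $\alpha\to0$. Then $W(t_1)\lesssim Y_0^{-2}$, so $|t_1|\lesssim L^{3/4}$. Since $W$ is submultiplicative and $\alpha^N\gtrsim Y_0^2W(t_1)$, we have, with centre $t_1$,
\begin{equation}\label{norm}
\begin{gathered}
\|Z_\nu(t)\|_{\W_\sigma}\le\alpha^{w_\nu}(2W(t-t_1))^{w_\nu/N}\quad(\nu\ne0),\\
b(t)+\|B(t)\|_{W^{1,\infty}}\lesssim\alpha^{N/2}\jp{t-t_1}^{1/3},\qquad e=o^*(\alpha^N).
\end{gathered}
\end{equation}
Moreover all the $Z_\nu$, including $Z_0$, are $O^*(\rho)$, and so is $B$ in $W^{1,\infty}$. We now translate $t_1$ to $0$. The window in which \eqref{loc} holds still exhausts $\R$.

\emph{Step 4: expansion.} Put $J^{(0)}=Z$ and $J^{(j+1)}=Z+\mathcal S\Nn(\T J^{(j)},B)$. By \eqref{fix}, each iteration gains a factor $\rho$, up to the error $o^*(\alpha^N)$. Since $\rho^n=o(\alpha^N)$,
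$$J=J^{(n)}+o^*(\alpha^N).$$
Call \emph{atoms} the $Z_\nu$, and the two components $(B,0)$ and $(0,\bar B)$, to which we give the frequencies $\nu=\omega$ and $\nu=-\omega$. After substituting $J^{(n)}$ for $J$, both sides of \eqref{eqJ} become, up to $o^*(\alpha^N)$, finite sums of multilinear terms in at most $n_1$ atoms. All operators involved commute with time translations. So a term with atoms of frequencies $\nu_i$ has spectrum within $2n_1\delta$ of $\sum\nu_i$. By \eqref{norm} it is $O^*(\alpha^{\sum w_{\nu_i}})$, with an extra factor $\rho$ if some $\nu_i=0$. By the choice of $\delta$ there is, for each such sum $\mu$, a smooth cutoff $q_\mu(D)$ which keeps exactly the terms with $\sum\nu_i=\mu$.

Let $\Lambda$ be the set of nonempty sums, not exceeding $N$, of the $\nu>0$ in $\Sigma_0$ with $w_\nu=\nu$. These generators are the elements of $\Sigma$, together with $\omega$ if $N=2\omega$. A term of frequency $\mu\in\Lambda$ is $O^*(\alpha^\mu)$. It is $o^*(\alpha^\mu)$ unless all its atoms have frequencies among these generators.

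If $N>2\omega$, then $\omega\notin\Z\Sigma$. A term of frequency $\omega$ must then contain an atom of frequency $\pm\omega$. So it is $O^*(\alpha^{N/2})$, and it is $o^*(\alpha^{N/2})$ if it is nonlinear. In this case we treat $\mu=\omega$ along with the $\mu\in\Lambda$, using the normalization $\alpha^{N/2}$ instead of $\alpha^\mu$ and putting $S_\omega=0$.

\emph{Step 5: the limit.} Along a subsequence the normalized $Z_\nu$ converge weakly in $\W_\sigma$, locally uniformly in $t$, and $\alpha^{-N/2}(B,0)$ converges in $C^1_{\rm loc}$ to some $B_\omega$. Put $B_\mu=0$ for $\mu\ne\omega$. We use the compactness in Lemma \ref{T}, the spare weight in $\Nn$, and dominated convergence. They show that every normalized term on the right of \eqref{eqJ} converges strongly in $\W_\sigma$. Thus $\alpha^{-\mu}q_\mu(D)J\to J_\mu$ strongly. With $X_\mu=\T J_\mu+B_\mu$ we obtain
\begin{equation}\label{lim}
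\begin{gathered}
J_\mu=V(\T^+J_\mu+B_\mu)+S_\mu=VX_\mu+S_\mu,\\
(\sigma_3D+\Delta-\omega)X_\mu=J_\mu .
\end{gathered}
\end{equation}
Here $S_\mu$ is formed from the $X_\nu$ with $\nu\in\Lambda$ and $\nu<\mu$, as in \eqref{formal}. The monomials omitted from $\Nn$ do not matter, since their weight exceeds $N$. The last equation is the limit of \eqref{NLS}, by \eqref{loc} and \eqref{contra}. Also $B_\omega=\K^+\Pi J_\omega$, by dominated convergence: the bound $\jp t^{1/3}$ in \eqref{norm} is integrable against $\jp t^{-3/2}$.

We show by induction on $\mu$ that $J_\mu(t)=e^{-\im\mu t}J_\mu(0)$. By the inductive hypothesis $S_\mu$ has this form. The spectrum of $J_\mu$ lies near $\mu$. Let $\chi\in C_c^\infty$ be supported near $\mu$, with $\mu\notin\operatorname{supp}\chi$. Then \eqref{lim} gives $\chi(D)(1-VR(D))J_\mu=0$, so $\chi(D)J_\mu=0$ by Lemma \ref{spec}. Hence $e^{\im\mu t}J_\mu$ is a polynomial.

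If $\mu\notin\Sigma_0$, this polynomial is constant because $1-VR(\mu)$ is invertible. If $\mu\in\Sigma_0$, then $J_\mu=q(D-\mu)J_\mu$ is the limit of the normalized $Z_\mu$. Since $W(t)\to\jp t^{2/3}$, \eqref{norm} shows that it grows more slowly than $|t|$. So it is again constant.

Each $X_\mu(0)$ is localized. Indeed $\T J_\mu\in\X_{2\sigma/3}$, and $B_\omega(0)=(m_0\Delta^{-1}J^1_\omega(0),0)$ tends to $0$ at infinity. By \eqref{lim} the family $(X_\mu(0))_{\mu\in\Lambda}$ solves \eqref{formal}, so it vanishes by (H5). If $N>2\omega$, the additional function $X_\omega$ vanishes because $\omega\notin\Sigma$. So all the $J_\mu$ vanish, and $\alpha^{-w_\nu}\|Z_\nu(0)\|_{\W_\sigma}\to0$ for all $\nu\ne0$. But one of these quantities equals $1$, by the definition of $\alpha$. \qed

\section{Dispersion: proof of Theorem \ref{crit}}\label{s5}

\begin{proposition}\label{L4}
For small $\varepsilon$ we have $\|Y\|_{L^4}+\|E\|_{L^2W^{1,6/5}}\lesssim1$, uniformly in $T$.
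\end{proposition}
\proof Given $t$, choose $t_0$ at which $Y(\cdot)\jp{t-\cdot}^{-1/3}$ is at least half its supremum. Then $t_0$ satisfies the hypothesis of Proposition \ref{key}, and
$$Y(t)^2\le4\jp{t-t_0}^{-2/3}Y(t_0)^2\lesssim\sup_{t'}\jp{t-t'}^{-2/3}G(t').$$
Since $\jp t^{-4/3}$ is integrable, $\|Y\|_{L^4}^2\lesssim\|G\|$. By \eqref{G} and \eqref{E}, $\|G\|\lesssim1+\varepsilon\|G\|$. \qed

\medskip
By Fatou's lemma we may now take $T=\infty$. The source $f(u)$ is bounded in $L^1$. So $e^{-\im t\Delta}u(t)$ has a weak limit $h_+$ in $H^1$, and
$$w(t):=u(t)-e^{\im t\Delta}h_+=\K^-F+\K^-E .$$
Thus $g_-=e^{\im t\Delta}h_++\K^-E$ and $g_+=e^{\im t\Delta}u_0+\K^+E$ for $t\ge0$. By Proposition \ref{L4}, $\K^-E\to0$ in $H^1$. Also $g_--g_+$ is a free wave in $H^1$. For any $h\in H^1$ we have $(1-\vartheta_j)m_je^{\im t\Delta}h\to0$ in $H^1$, by density and the proof of Lemma \ref{T}. Put $B_-=\K^-\Pi F$. Then $B-B_-=m_0(g_--g_+)=e^{\im t\Delta}h'$ with $h'\in L^2$, and \eqref{dec} becomes
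\begin{equation}\label{w}
w(t)=A(t)+B_-(t)+o_{H^1}(1).
\end{equation}
In particular $B_-$ is bounded in $L^2$.

\begin{lemma}\label{dd}
$T^{-1}\int_0^T\|B_-(t)\|_{H^1}^2dt\to0$ as $T\to\infty$.
\end{lemma}
\proof The frequencies are bounded, so it suffices to consider the $L^2$ norm. Since $e^{-\im t\Delta}B_-(t)\rightharpoonup0$, we have $\|B_-\|_{L^2}^2=(B_-,B)_{L^2}+o(1)$. By dispersion,
$$|(B_-(t),B(t))_{L^2}|\lesssim\iint_{t'<t<t''}\jp{t''-t'}^{-3/2}b(t')b(t'')\,dt'dt''.$$
The average of the right hand side over $[0,T]$ is at most
$$T^{-1}\,\|b\|_{L^1(-\infty,T)}\,\big\|\min(h,T)\jp h^{-3/2}\big\|_{L^{4/3}(0,\infty)}\,\|b\|_{L^4}.$$
The second factor is $o(T^{3/4})$, because $b\in L^4$ and $b$ decays rapidly as $t\to-\infty$. The third is $O(T^{1/4})$. \qed

\medskip
Since also $d\in L^{4M}$, there are $t_k\to\infty$ with $\|B_-(t_k)\|_{H^1}+\|\eta(t_k)\|_\ul\to0$. We may assume that $(\omega(t_k),v(t_k))\to(\omega_+,v_+)$. Free waves tend to $0$ in $\|\cdot\|_\ul$, and $A(t,\cdot+y(t))$ is bounded in $\X_s$. Hence \eqref{w} gives $w(t_k)-\Phi_{P(t_k)}\to0$ in $H^1$. It follows that $e^{-\im t_k\Delta}\eta(t_k)\to h_+$, so $\|h_+\|_{H^1}\lesssim\varepsilon$.

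We have $e^{-\im t\Delta}w\rightharpoonup0$, and $e^{\im t\Delta}h_+\to0$ in $L^4\cap L^6$. By the conservation laws, $\mathcal I(w(t))$ therefore has a limit as $t\to\infty$. Along $t_k$ this limit is $\mathcal I(\Phi_{(0,0,\omega_+,v_+)})$. By Lemma \ref{mod}(3) the distance from $w(t)$ to the orbit of this soliton tends to $0$. By Lemma \ref{mod}(2) we may use the modulation parameters $\theta(t),y(t)$ in \eqref{scat}. Theorem \ref{crit} is proved. \qed

\begin{remark}
Lemma \ref{mod}(2) now gives $\dot y\to v_+$ and $\dot\theta\to\omega_++|v_+|^2/4$. Also $\eta=(A+B-\Phi_P)+g$, where $g$ is bounded in all admissible spaces $L^p_tW^{1,q}_x$. The first term is bounded in $W^{1,4}+W^{1,\infty}$ and tends to $0$ in $L^6$, hence uniformly. This corresponds to the second assertion of \cite[Theorem 1.1]{Cu2}.
\end{remark}

\section{Formal breathers and perturbations of $\beta$}\label{s6}

From now on $r=|x|$, $\kappa=\sqrt\omega$ and $\kappa_\mu=\sqrt{\omega-\mu}$, which is imaginary for $\mu>\omega$. Let $\Hh_{\mu,\ell}$ be the radial part of $\Hh_\mu$ on spherical harmonics of degree $\ell$, and let $\jp{X,X'}=\int_0^\infty X\cdot X'\,r^2dr$. A radial solution is \emph{regular} if it is $O(r^\ell)$ at $0$. We have $r\phi\sim ce^{-\kappa r}$ with $c>0$, and $V=O(\phi^2)$. The number $\epsilon>0$ is arbitrarily small.

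\subsection{Reduction to chains}

A \emph{chain} of order $N$ consists of $\lambda>0$, an integer $\ell\ge0$, and regular localized radial functions $X_n$, $1\le n\le N/\lambda$, not all zero, such that
\begin{equation}\label{chain}
\Hh_{n\lambda,n\ell}X_n+S_n=0 .
\end{equation}
Here $S_n$ is the coefficient of $z^n$ in $\mathbf f((\phi,\phi)+\sum_{k<n}X_kz^k)$.

\begin{lemma}\label{red}
If there is a formal breather of order $N$, there is a chain of order $N$. If $\Sigma$ is linearly independent over $\Q$, we may take $X_1\ne0$.
\end{lemma}
\proof By induction and Lemma \ref{spec}, each $X_\mu$ contains finitely many spherical harmonics. Let $\varsigma$ be the largest ratio degree$/\mu$ that occurs. View the component of $X_\mu(r\,\cdot)$ of degree $\varsigma\mu$ as a harmonic polynomial, and evaluate it at a vector $\mathbf n\in\C^3$ with $\mathbf n\cdot\mathbf n=0$.

The product of two homogeneous harmonic polynomials equals its top harmonic component modulo $|x|^2$. So this evaluation is multiplicative on top components. The resulting radial functions therefore solve \eqref{formal} with $\Hh_{\mu,\varsigma\mu}$. A harmonic polynomial vanishing at all such $\mathbf n$ is divisible by $|x|^2$, hence zero. So for a suitable $\mathbf n$ the new family is nonzero.

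Next choose a $\Q$--linear $l:\R\to\R$ such that $l(\mu)/\mu$ takes different values at incommensurable frequencies of the family. Keep only the frequencies which maximize $l(\mu)/\mu$. A sum of frequencies has the maximal ratio exactly when every summand does, so \eqref{formal} still holds. The remaining frequencies generate a group $\lambda\Z$, and $\ell=\varsigma\lambda$ is an integer.

The lowest frequency of the chain lies in $\Sigma$. So does the lowest one that is not a multiple of it, if there is one, because its source vanishes. This gives the last claim. \qed

\medskip
For a chain let $\rho_n=\limsup_{r\to\infty}r^{-1}\log(|X_n|/\phi)\le\kappa$ and $\alpha=\max_n\rho_n/n$. We call the chain \emph{active} if $\alpha>0$.

\begin{lemma}\label{act}
In an active chain there is exactly one $n_*$ with $\rho_{n_*}=\alpha n_*$. We have $n_*\lambda\le\omega$ and
$$rX_{n_*}=r^{p'}e^{-\kappa_{n_*\lambda}r}\big((c_*,0)+o(1)\big)$$
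for some $c_*\ne0$ and $p'\le0$. The second component of $X_{n_*}$ is $O(\phi)$.
\end{lemma}
\proof Let $\rho_n=\alpha n$, so that $\alpha n\le\kappa$. Since $\mathbf f$ vanishes to third order at $0$, we have $VX_n+S_n=O(\phi^3e^{(\alpha n+\epsilon)r})$. By variation of constants, $X_n$ is a solution of the system with $V=0$, plus $O(\phi^3e^{(\alpha n+2\epsilon)r})$. The only localized free solution that decays more slowly than $\phi$ is the stated one, which needs $n\lambda\le\omega$. Hence $\alpha=(\kappa-\kappa_{n\lambda})/n$. This expression is strictly increasing in $n$. \qed

\subsection{The radial system at infinity}

By Levinson's theorem \cite[Ch.\ 3]{CL}, $\Hh_{\mu,\ell}X=0$ has a basis of solutions with
$$rX\sim e^{\pm\kappa_{-\mu}r}(0,1),\qquad rX\sim e^{\pm\kappa_\mu r}(1,0).$$
For $\mu=\omega$, replace $e^{\pm\kappa_\mu r}$ by $r^{\ell+1}$ and $r^{-\ell}$. Let $\xi_{\mu,\ell}$ be the solution with the fastest decay. It solves a Volterra equation, and it is $C^1$ in $(\beta,\omega,\mu)$, also across $\mu=\omega$. Let $\mathcal E_{\mu,\ell}$ be the span of the three solutions other than the one with the fastest growth.

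The Wronskian $r^2(\partial_rX\cdot X'-X\cdot\partial_rX')$ is a symplectic form on the solutions. The regular ones form a Lagrangian plane, and $\mathcal E_{\mu,\ell}=\xi_{\mu,\ell}^\perp$. So if $\mu\notin\Sigma\cup\{\omega\}$, the regular solutions in $\mathcal E_{\mu,\ell}$ form a line, spanned by a real $w_{\mu,\ell}$. It is not localized, so
\begin{equation}\label{wasy}
rw_{\mu,\ell}=\big(\Re(Ce^{\kappa_\mu r}),0\big)+o(e^{r\Re\kappa_\mu}),\qquad C\ne0 .
\end{equation}
The integral equation for $\mathcal E_{\mu,\ell}$ shows that $w_{\mu,\ell}$ can be chosen $C^1$ in the parameters, with derivatives $O(e^{(\Re\kappa_\mu+\epsilon)r})$.

Call $\lambda\in\Sigma$ \emph{fast} if $\xi_{\lambda,\ell}$ is regular for some $\ell$, and \emph{slow} otherwise. Embedded eigenvalues are fast. For a slow $\lambda$, each sector contains at most one localized solution up to a factor, and it is asymptotic to the decaying solution of type $(1,0)$.

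A real eigenfunction $X\in L^2$ with frequency $\lambda>0$ satisfies
\begin{equation}\label{krein}
\lambda\jp{\sigma_3X,X}=\jp{L_-(X^1-X^2),X^1-X^2}>0,
\end{equation}
where $L_-=-\Delta+\omega+\beta(\phi^2)\ge0$ acts in the given sector. Indeed $L_\mp(X^1\mp X^2)=\lambda(X^1\pm X^2)$, and equality in \eqref{krein} would force $X=0$.

\subsection{Perturbations in the tail}

By (H3), stable ground states near a given one are parametrized by $(\beta,\omega)$. A dot, or the letter $d$, denotes the derivative in the direction $\dot\beta=h$, with $\omega$ fixed. Let $\psi_0$ be the radial solution of $L_+\psi_0=0$ on $r>0$ with $\psi_0\sim\phi$ at infinity. For real $k\in C_c^\infty(0,1)$ and large $L$, define $h=h_{k,L}\in C_c^\infty(0,\infty)$ by
$$h(\phi(r)^2)=(r^2\phi\psi_0)^{-1}\partial_r\big(r^2\phi\psi_0\,k(r-L)\big).$$
This is possible because $\phi$ takes each small value only once. We have $L_+\dot\phi=-h(\phi^2)\phi$ and $\int h(\phi^2)\phi\psi_0r^2dr=0$. By variation of constants, $\dot\phi=O(\phi)1_{r>L}$. Hence, with $s=\phi^2$,
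\begin{equation}\label{Vdot}
\dot V=h(s)\begin{pmatrix}1&0\\0&1\end{pmatrix}+sh'(s)\begin{pmatrix}1&1\\1&1\end{pmatrix}+O(\phi^2)1_{r>L}.
\end{equation}
As $L\to\infty$, the function $h(\phi(L+\cdot)^2)$ tends to $k'-2\kappa k$ in $C^\infty$, and $s\partial_s$ becomes $-\partial_r/2\kappa$. Put $\hat k(\gamma)=\int ke^{\gamma r}dr$. If $\Theta\sim r^{p'}e^{\gamma r}$ and $Q$ is a polynomial, it follows that
\begin{equation}\label{mellin}
\int(Q(s\partial_s)h)(\phi^2)\,\Theta\,dr=L^{p'}e^{\gamma L}\Big(-(\gamma+2\kappa)Q\Big(\frac\gamma{2\kappa}\Big)\hat k(\gamma)+o(1)\Big).
\end{equation}

We say that a real linear functional $l$ has \emph{exponent} $\gamma$ if, for all $k$,
$$l(h_{k,L})=L^{p'}\big(\Re[Ce^{\gamma L}\hat k(\gamma)]+o(e^{L\Re\gamma})\big).$$
Here $p'$ is real and $C\ne0$, with $C$ real if $\gamma$ is real. We identify $\gamma$ with $\bar\gamma$. \emph{Functionals with distinct exponents are linearly independent.} Indeed, in a vanishing combination keep those with the largest $(\Re\gamma,p')$, and choose $k$ so that $\hat k$ vanishes at all their exponents but one.

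For each $\lambda\in\Sigma$ fix a sector $\ell$ containing a localized solution, which we take to be $\xi_{\lambda,\ell}$ if $\lambda$ is fast. We distinguish three \emph{kinds} of modes: slow with $\lambda<\omega$, slow with $\lambda=\omega$, and fast.

\begin{lemma}\label{freq}
Near $(\beta,\omega)$ there is a real $C^1$ function $\Lambda$, and in the fast case a second one $\Psi$, with the following properties. If nearby parameters have a mode of the same kind in the sector $\ell$, with frequency $\lambda'$ near $\lambda$, then $\lambda'=\Lambda$, and in the fast case $\Psi=0$. The exponent of $d\Lambda$ is $-2\kappa_\lambda$ in the slow cases and $-2\kappa_{-\lambda}$ in the fast case. The exponent of $d\Psi$ is one of $-\kappa_{-\lambda}\pm\kappa_\lambda$.
\end{lemma}
\proof Let the mode $X$ be slow. The Lyapunov--Schmidt reduction of $X=R(\mu)VX$ gives one real equation $\mathsf T=0$, with $d\mathsf T=\jp{\dot VX,X}$. If $\lambda<\omega$, then $\partial_\mu\mathsf T=-\jp{\sigma_3X,X}\ne0$ by \eqref{krein}, and we solve for $\mu=\Lambda$. If $\lambda=\omega$, we keep $\mu=\omega$ and put $\Lambda=\omega+\mathsf T$. Now use \eqref{Vdot} and \eqref{mellin}, with $Q(t)=1+t$ and $\gamma=-2\kappa_\lambda\ne-2\kappa$.

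Let the mode $\xi=\xi_{\lambda,\ell}$ be fast. Take a $C^1$ basis $w_1,w_2$ of real regular solutions, with $w_1=\xi$ at the base point. Let $\mathsf T_i$ be the Wronskian of $\xi_{\mu,\ell}$ and $w_i$. Then $\xi_{\mu,\ell}$ is regular exactly when $\mathsf T_1=\mathsf T_2=0$. At the base point $w_i\in\mathcal E_{\lambda,\ell}$. So Green's formula gives $d\mathsf T_i=-\jp{\dot V\xi,w_i}$ and $\partial_\mu\mathsf T_1=\jp{\sigma_3\xi,\xi}\ne0$. Solve $\mathsf T_1=0$ by $\mu=\Lambda$, and let $\Psi=\mathsf T_2|_{\mu=\Lambda}$.

The exponent of $d\Lambda$ is found as before. The leading behaviour of $w_2$ is of type $(1,0)$. So \eqref{mellin} applies to $\jp{\dot V\xi,w_2}$ with $Q(t)=t$ and $\gamma=-\kappa_{-\lambda}\pm\kappa_\lambda$. If this $\gamma$ is real, it lies in $(-2\kappa,0)$, so the coefficient is not zero. The multiple of $d\Lambda$ contained in $d\Psi$ is of lower order. \qed

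\begin{lemma}\label{Gam}
Consider an active chain of order $N$, and let $m=\#\Sigma$. Consider also the chains close to it, for nearby $(\beta,\omega)$, with the same $\ell$ and, if $\omega/\lambda$ is an integer, the same value of $\omega/\lambda$. To each of these we can attach a parameter $c\in\R^{m'}$, where $m'\le4m+1$, so that the following holds. For each $n=jn_*$ with $\omega<n\lambda\le N$ and $n\lambda\notin\Sigma$, there is a real $C^1$ function $\Gamma_n(\beta,\omega,c)$ which vanishes at all these chains. Its differential $d\Gamma_n$, at fixed $c$, has the non real exponent $\alpha n-\kappa+\kappa_{n\lambda}$.
\end{lemma}
\proof Write \eqref{chain} as $X_i=R(i\lambda)(VX_i+S_i)$, in the space of continuous functions with $X^1=o(e^{\epsilon'r})$ and $X^2=o(e^{-\epsilon r})$, where $\epsilon'\ll\epsilon$. Each monomial of $S_i^1$ contains at least one factor $\phi$ or $X^2$, and each monomial of $S_i^2$ contains at least two. So the equations are $C^1$ in all variables, including $\lambda$ when no $i\lambda$ equals $\omega$.

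The operator $1-R(i\lambda)V$ is Fredholm of index $0$. Its kernel is trivial unless $i\lambda\in\Sigma$, and it has complex dimension at most $2$. Let $c$ consist of the Lyapunov--Schmidt coordinates along these kernels, and of $\lambda$ if $\omega/\lambda$ is not an integer. Solving the projected equations in turn gives $C^1$ functions $X_i(\beta,\omega,c)$, which reproduce every nearby chain.

Put $w=w_{n\lambda,n\ell}$ and $\Gamma=\jp{S_n,w}$. In a chain $X_n$ is localized, and $VX_n+S_n$ decays exponentially. As $n\lambda>\omega$, $X_n$ decays exponentially too, and so $\Gamma=0$. From $S_n=-\Hh_{n\lambda,n\ell}X_n$ and $\Hh_{n\lambda,n\ell}\dot w=-\dot Vw$ we get
\begin{equation}\label{dG}
d\Gamma=\jp{\dot S_n+\dot VX_n,w}.
\end{equation}
The terms of $\dot S_i+\dot VX_i$ in which $h$ appears explicitly are supported in $[L,L+1]$, and they are $O(e^{(\alpha i-\kappa+\epsilon)L})$. By induction, the norm of $\dot X_i$ is $O(e^{(\alpha i-\kappa+C\epsilon)L})$. So $\dot\phi$ and the $\dot X_i$ with $i<n$ contribute $O(e^{(\alpha(n-1)-\kappa+C\epsilon)L})$ to \eqref{dG}.

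By Lemma \ref{act}, the only explicit monomial of full size is $(X^1_{n_*})^j$. By \eqref{wasy} only the first component of the source matters. There this monomial appears as
$$\frac1{j!}(sh)^{(j)}(\phi^2)\,\phi^{j-1}(X^1_{n_*})^j=(Q(s\partial_s)h)(\phi^2)\,\phi\,\Big(\frac{X^1_{n_*}}\phi\Big)^j,$$
with $Q(t)=(t+1)t\cdots(t-j+2)/j!$. Apply \eqref{mellin} with $\gamma=\alpha n-\kappa\pm\kappa_{n\lambda}$. Since $\gamma$ is not real, the coefficient is not zero. We take $\Gamma_n=\Re(\bar c_*^{\,j}\Gamma)$. \qed

\begin{lemma}\label{fast}
Let $\xi=\xi_{\lambda,\ell}$ be regular, with $\lambda/\omega$ transcendental and $2\lambda\notin\Sigma$. Suppose that $X_1=\xi$ extends to a chain of order $2\lambda$ which is not active. Then there is a real $C^1$ function $\Gamma(\beta,\omega)$ which vanishes at all nearby parameters with these properties, and $d\Gamma$, $d\Psi$ are linearly independent.
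\end{lemma}
\proof Put $\Gamma=\jp{S_2,w}$, where $w=w_{2\Lambda,2\ell}$ and $S_2$ is formed from $\xi_{\Lambda,\ell}$. When $\xi_{\Lambda,\ell}$ is not regular, we first glue it near $r=1$ to the projection of its Cauchy data on the regular solutions. In a chain which is not active, $X_2=O(\phi e^{\epsilon r})$. Since $\Re\kappa_{2\lambda}<\kappa$, Green's formula gives $\Gamma=0$.

We have $S_2=O(\phi|\xi|^2)$, which decays faster than $\xi_{2\lambda,2\ell}$. Solving from infinity gives
$$X_2=c_2\xi_{2\lambda,2\ell}+O(e^{-(\kappa+2\kappa_{-\lambda})r}).$$
Put $\gamma=\kappa_{2\lambda}-\kappa_{-2\lambda}$ if $c_2\ne0$, and $\gamma=\kappa_{2\lambda}+\kappa-2\kappa_{-\lambda}$ if $c_2=0$. Also put $\gamma_1=-2\kappa_{-\lambda}$ and $\gamma_{2,3}=-\kappa_{-\lambda}\pm\kappa_\lambda$.

Normalize $\omega=1$. The numbers $1\pm\lambda$ and $1\pm2\lambda$ are independent modulo squares in $\Q(\lambda)$. So $\kappa_{2\lambda}\notin\Q(\lambda,\kappa_\lambda,\kappa_{-\lambda},\kappa_{-2\lambda})$. Hence $\gamma$ differs from $0$, from $\pm2\kappa$, and from the $\gamma_i$ and $\bar\gamma_i$.

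Choose $k$ with $\hat k(\gamma_i)=0$ for $i=1,2,3$ and $\hat k(\gamma)\ne0$. Consider the three functionals $\jp{\dot V\xi,X}$, with $X$ in the basis of $\mathcal E_{\lambda,\ell}$. By \eqref{mellin}, after normalization they converge to the independent functionals $\hat k(\gamma_i)$. We can therefore correct $k$ by $o(1)$, within a fixed finite dimensional space, so that all three vanish at $h=h_{k,L}$.

For this $h$ we have $d\Lambda=d\Psi=0$. On $r<L$ the function $\dot\xi$ is a solution lying in $\mathcal E_{\lambda,\ell}^\perp$, so it is a multiple of $\xi$. By the Volterra equation, $\dot\xi=c\,\xi+O(|\xi|)1_{r>L}$.

Now use \eqref{dG} with $n=2$. The term $c\,\xi$ contributes $2c\,\Gamma=0$. The rest of $\dot\xi$, and $\dot\phi$, contribute exponentially less than $e^{L\Re\gamma}$. The explicit terms are led by $sh'X_2^2w^1$ and $\frac12s^2h''\phi^{-1}(\xi^2)^2w^1$, where upper indices on $X_2$, $\xi$, $w$ denote components. If $c_2\ne0$ the first dominates, because $\kappa+\kappa_{-2\lambda}<2\kappa_{-\lambda}$. If $c_2=0$ the second dominates. By \eqref{mellin}, with $Q(t)=t$ or $Q(t)=t(t-1)/2$, we get $d\Gamma(h)\ne0$ for suitable large $L$. Since $d\Psi\ne0$ and $d\Psi(h)=0$, the lemma follows. \qed

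\section{Genericity: proof of Theorem \ref{gen}}\label{s7}

Write $\Sigma=\{\lambda_1,\dots,\lambda_m\}$ and $x_i=\lambda_i/\omega$. Let $\mathrm{tr}$ be the transcendence degree of $\Q(x_1,\dots,x_m)$. Put $N_0=2\max(\Sigma\cup\{\omega\})+(4m+3)\omega$.

\begin{lemma}\label{cases}
If (H5) fails, one of the following holds.
\begin{itemize}
\item[(a)] $\mathrm{tr}\le m-2$.
\item[(b)] $\mathrm{tr}=m-1$ and some $\lambda_j$ is fast. Moreover $x_j$ is algebraic, or $1,x_1,\dots,x_m$ are linearly dependent over $\Q$.
\item[(c)] $\mathrm{tr}=m-1$, all the $\lambda_i$ are slow, $\omega\in\Z\Sigma$, and there is a chain of order $2\omega$.
\item[(d)] There is an active chain of order $N_0$.
\item[(e)] The hypotheses of Lemma \ref{fast} hold for some $\lambda$ and $\ell$.
\end{itemize}
\end{lemma}
\proof Assume that (a), (b) and (d) fail. Suppose first that $\omega\in\Z\Sigma$. Then $\mathrm{tr}=m-1$ and all the $\lambda_i$ are slow, so $\max\Sigma\le\omega$. As (H5) fails, Lemma \ref{red} gives (c).

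Suppose now that $\omega\notin\Z\Sigma$. Then there is a chain of order $N_0$, and it is not active. Its first nonzero coefficient is $O(\phi e^{\epsilon r})$, so it is a multiple of a regular $\xi_{\lambda_j,\ell}$. Since (a) and (b) fail, $x_j$ is transcendental and $\Sigma$ is linearly independent over $\Q$. By Lemma \ref{red} and a rescaling of $z$, we may take $X_1=\xi_{\lambda_j,\ell}$. This is (e). \qed

\medskip
By a \emph{configuration} we mean a stable ground state in one of these cases, together with its modes and its chain. Its \emph{discrete data} are the case, $m$, the sectors and kinds of the modes, the polynomial relations used below, and $\omega/\lambda$ when this is an integer. There are countably many possible discrete data.

\begin{lemma}\label{two}
Near each configuration there is a $C^1$ map $\Xi(\beta,\omega,c)\in\R^{m'+2}$, with $c\in\R^{m'}$ and $m'\ge0$, which vanishes at all nearby configurations with the same discrete data. Its differential in $\beta$ maps $C_c^\infty(0,\infty)$ onto $\R^{m'+2}$.
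\end{lemma}
\proof Let $\Lambda_i$ be given by Lemma \ref{freq}, and let $\boldsymbol\Lambda=(\Lambda_i/\omega)_i$. The $d\Lambda_i$ have distinct real exponents, so they are independent.

In case (a), two of the $x_i$ are algebraic over a transcendence basis chosen among the others. Their minimal polynomials give $Q_1,Q_2\in\Q[x]$ which vanish at $x$ and have independent gradients there. Take $\Xi=(Q_1(\boldsymbol\Lambda),Q_2(\boldsymbol\Lambda))$.

In cases (b) and (c), the ideal of rational polynomials vanishing at $x$ is prime of height one. So it is generated by the given irreducible relation $Q$, which is linear or involves only $x_j$. In both situations $\nabla Q(x)\ne0$.

In case (b) take $\Xi=(Q(\boldsymbol\Lambda),\Psi_j)$. It suffices that the exponent $-\kappa_{-\lambda_j}\pm\kappa_{\lambda_j}$ of $d\Psi_j$ differs from those of the $d\Lambda_i$. If it is real, it exceeds $-2\kappa$, so it can only coincide with $-2\kappa_{\lambda_i}$ for a slow $\lambda_i$. Squaring twice then gives
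$$(2x_i-1)^2+x_j^2=1 .$$
This irreducible quadric involves both variables, so it is not a multiple of $Q$. This is a contradiction.

In case (c), $Q$ is linear with a nonzero constant term. So $\Sigma$ is independent over $\Q$, and we may assume that $X_1\ne0$. Then $\lambda=\lambda_j$ is slow and the chain is active. The only kernel in Lemma \ref{Gam} occurs at order $1$, and it has dimension one. We normalize its coordinate to $1$ by rescaling $z$. If $\lambda$ is a parameter, we substitute $\lambda=\Lambda_j$, computed in the sector of the chain, which we take as the sector fixed for $\lambda_j$.

Since $n_*\lambda\le\omega$, some multiple $n$ of $n_*$ has $\omega<n\lambda\le2\omega$, and $n\lambda\notin\Sigma$. Take $\Xi=(Q(\boldsymbol\Lambda),\Gamma_n)$. The differential of the second component is $d\Gamma_n$ plus a multiple of $d\Lambda_j$. As $d\Gamma_n$ has a non real exponent, it is independent of the $d\Lambda_i$.

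In case (d), at least $4m+3\ge m'+2$ multiples $n$ of $n_*$ satisfy $\max(\Sigma\cup\{\omega\})<n\lambda\le N_0$. The corresponding $d\Gamma_n$ have distinct exponents. Let $\Xi$ consist of $m'+2$ of these $\Gamma_n$.

In case (e) take $\Xi=(\Psi,\Gamma)$, from Lemma \ref{fast}. \qed

\medskip
We can now finish. For each $\Xi$ choose $h_1,\dots,h_{m'+2}$ on whose span $\partial_\beta\Xi$ is invertible. Take a small closed neighbourhood $\mathcal U$ of $\beta$ and a compact neighbourhood $\mathcal C$ of $(\omega,c)$ on which this persists. The set
$$\mathcal Z=\{\beta'\in\mathcal U:\ \Xi(\beta',\omega',c')=0\text{ for some }(\omega',c')\in\mathcal C\}$$
is closed. Consider any translate of $\operatorname{span}\{h_i\}\cong\R^{m'+2}$. By the implicit function theorem, its intersection with $\mathcal Z$ is covered by countably many $C^1$ images of subsets of $\R^{m'+1}$. So this intersection is Lebesgue null. Hence $\mathcal Z$ is nowhere dense and Haar null.

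All the maps $\Xi$ depend on $\beta$ only through finitely many derivatives on a compact interval. So the neighbourhoods can be taken in the separable metrizable topology of $C^\infty_{\rm loc}$. The remaining components of a configuration also lie in separable spaces, since $\epsilon$ and $\epsilon'$ in Lemma \ref{Gam} may be taken rational. By Lindel\"of's theorem, countably many neighbourhoods cover all configurations. By Lemma \ref{cases}, the corresponding sets $\mathcal Z$ contain every $\beta$ for which (H5) fails at some stable ground state. This proves Theorem \ref{gen}.

A countable union of Haar null sets is Haar null \cite{HSY}. Together with Theorem \ref{crit}, this gives Theorem \ref{main}. \qed

\end{document}
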